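# Smooth stable norms with irrational vertices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Babenko and Balacheff proved that, in dimension $m\ge3$, every symmetric polytope with rational vertex directions is the stable ball of a smooth metric in any conformal class. We prove the same for every symmetric polytope whose vertices have rational rank less than $m/2$, and we show that rank greater than $m/2$ is impossible. This classifies the polytopal stable balls in every odd dimension $m\ge3$. It also gives $C^\infty$ counterexamples to Mather's conjecture on the differentiability of the $\beta$-function.

## 1. Introduction

Let $M$ be a closed connected $m$-manifold, and let $\Gamma\subset H_1(M;\mathbb R)$ be the lattice of integral classes. Smooth means $C^\infty$. The stable norm of a metric $g$ is determined by $\|\alpha\|_g=\lim_n L_g(n\alpha)/n$ for $\alpha\in\Gamma$, where $L_g(\alpha)$ is the least length of a loop in the class $\alpha$. Its unit ball is the *stable ball* $\mathcal B(g)$.

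A *vertex* of a convex body is a boundary point at which the supporting functionals span the dual space. The *rank* $\operatorname{rk}v$ of a class $v$ is the dimension of the smallest subspace that contains $v$ and is spanned by elements of $\Gamma$. Thus rank one means rational direction. All polytopes below are convex, symmetric about $0$, and have nonempty interior.

### Previous results

* **Realization.** Extending Hedlund's example [He], Babenko and Balacheff [BB, Théorème B] realized every polytope with vertices of rank one, in every conformal class, when $m\ge3$. Jotz [Jo] and, on tori, Jing, Tran and Yu [JTY] gave other proofs for the same class of polytopes.
* **Obstructions.** Burago, Ivanov and Kleiner [BIK] showed that on $\mathbb T^m$ no vertex has rank $m\ge2$. Massart [M1], improving a result of Osuna, proved that every vertex satisfies $2\operatorname{rk}v\le m+1$. He also excluded equality for time-periodic Lagrangians on surfaces, the analogue of $m=3$.
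* **Finite smoothness.** For each finite $r$, [BIK] gives $C^r$ metrics, on tori of dimension depending on $r$, whose stable norms are not differentiable at some irrational directions.

Mather conjectured that for $C^\infty$ Lagrangians the $\beta$-function is differentiable in $k$ directions at every $k$-irrational class; see [M1] and [M2, Question 1.9]. Jing, Tran and Yu [JTY, Remark 1] ask whether a polytopal stable ball of a smooth metric conformal to the flat metric on $\mathbb T^m$ must have rational vertex directions. To my knowledge, no smooth metric with a vertex of rank greater than one was known.

### New results

**Theorem 1.** *Let $(M,g)$ be a closed connected smooth Riemannian $m$-manifold. Let $K\subset H_1(M;\mathbb R)$ be a polytope each of whose vertices satisfies $2\operatorname{rk}v<m$. Then $K=\mathcal B(g')$ for a smooth metric $g'$ conformal to $g$.*

**Theorem 2.** *If $m\ge2$, every vertex of the stable ball of a smooth metric satisfies $2\operatorname{rk}v\le m$.*

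**Corollary.** *Let $m\ge3$ be odd. A polytope is the stable ball of a smooth metric on $M$ if and only if all its vertices have rank at most $(m-1)/2$. In that case it occurs in every conformal class.*

The rank-one case of Theorem 1 is exactly the theorem of Babenko and Balacheff. If $m>2b_1(M)$, Theorem 1 realizes every polytope.

For a geodesic Lagrangian, $\beta=\frac12\|\cdot\|_g^2$, and at a vertex $\beta$ is differentiable only in the radial direction. Hence Mather's conjecture fails on every $M$ with $m\ge5$ and $b_1\ge2$. The question of Jing, Tran and Yu has the answer yes for $m=3$ and no for $m\ge5$.

For $m\ge3$, one case remains undecided: $m$ is even and the largest rank of a vertex is exactly $m/2$.

### Method

We build an invariant set whose digits store the phase of an irrational rotation. Altering a digit must cost length. A smooth barrier that vanishes to infinite order on the set is too weak to ensure this, so we make the dynamics inspect the digits. They are stored in blocks, which move between the coordinates as in the Tower of Hanoi. Each block is regularly magnified to a scale that a smooth barrier can see. Altering a block between inspections costs roughly the square of its scale, and this is the source of the factor $2$.

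Section 2 proves Theorem 2. Section 3 constructs the dynamics, Section 4 places it in a given conformal class, and Section 5 proves Theorem 1.

## 2. Proof of Theorem 2

We combine the quadratic estimate used in [M1] with a density argument familiar from sharp forms of Sard's theorem [Ba].

Suppose that $v$ is a vertex of rank $k$ and $m\le2k-1$. Then $k\ge2$. Choose a basis $\xi_1,\dots,\xi_b$ of $H^1(M;\mathbb R)$ consisting of classes of dual norm $1$ with $\xi_i(v)=1$. On the cover $\bar M$ with deck group $\Gamma$, fix a point $o$ and put
$$u_i(x)=\inf_{\alpha\in\Gamma}\big(d(x,o+\alpha)+\xi_i(\alpha)\big).$$
These functions are finite and $1$-Lipschitz, and $u_i(x+\alpha)=u_i(x)+\xi_i(\alpha)$. Define a $\Gamma$-equivariant map $U:\bar M\to H_1(M;\mathbb R)$ by $\xi_i\circ U=u_i$. Let $u$ and $\xi$ be the averages of the $u_i$ and of the $\xi_i$.

Since $\xi(v)=1=\|v\|_g$, there are loops $c_n$ with $\xi([c_n])/\operatorname{length}(c_n)\to1$. Lift them to unit-speed curves defined on $\mathbb R$. The nonnegative periodic functions $1-(u\circ c_n)'$ have means tending to $0$. So their integrals tend to $0$ on suitable intervals whose lengths tend to infinity. Translating by $\Gamma$ and passing to a limit gives a minimizing geodesic $c$ with $u(c(t))=u(c(0))+t$ for all $t$. Each $u_i$ is $1$-Lipschitz, so $U(c(t))=U(c(0))+tv$.

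Let $A$ be the union of all such geodesics. It is closed and $\Gamma$-invariant, and hence so is $U(A)$. By Kronecker's theorem, $U(A)$ contains a $k$-dimensional affine subspace.

Fix $r_0>0$ below the injectivity radius. For $x=c(0)\in A$,
$$r_0-d(y,c(r_0))\le u_i(y)-u_i(x)\le d(y,c(-r_0))-r_0 .$$
The two bounds are independent of $i$, smooth near $x$, and agree to first order at $x$. Let $W$ be $U$ modulo $\mathbb Rv$. Then, uniformly for $x\in A$ and $y$ near $x$,
$$|W(y)-W(x)|\le C\,d(x,y)^2. \tag{1}$$

Suppose that $|W-W(x)|\le\varepsilon r^2$ on a small ball $B(x,r)$. Then $U(B(x,r))$ is covered by $C/(\varepsilon r)$ sets of diameter $C\varepsilon r^2$. Its $k$-dimensional Hausdorff content is therefore at most
$$C\varepsilon^{k-1}r^{2k-1}\le C\varepsilon^{k-1}r^m. \tag{2}$$
By (1) and (2), $U$ maps subsets of $A$ of volume zero to $\mathcal H^k$-null sets.

Let $x$ be a density point of $A$ and fix $n$. For small $r$, every $y\in B(x,r)$ is the end of a chain $x=x_0,\dots,x_n=y$ with $x_0,\dots,x_{n-1}\in A$ and steps at most $3r/n$. By (1), $|W(y)-W(x)|\le9Cr^2/n$. So at density points (2) holds with arbitrarily small $\varepsilon$. Vitali's covering theorem now gives $\mathcal H^k(U(A))=0$, a contradiction. ∎

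## 3. A diffeomorphism with a locked rotation vector

Put $\zeta(r)=\exp(-(\log 1/r)^{5/4})$ for $0<r<1$, and $\zeta(0)=0$. This increasing function is $O(r^n)$ for every $n$. In this section we use sup norms.

**Proposition 3.** *Let $p\ge0$ and $q\ge2p+2$. There is a constant $C_0=C_0(p,q)$ such that, for every $\theta\in\mathbb R^p$, there exist*

* *an orientation-preserving smooth diffeomorphism $F$ of $\mathbb R^q$,*
* *a nonempty, compact, totally disconnected set $Z=F(Z)$,*
* *finitely many disjoint closed boxes $\Pi_i$ whose interiors cover $Z$, and a map $H:\bigcup\Pi_i\to\mathbb Z^p$ that is constant on each box,*

*with the following property. For every $\eta>0$ there is $\rho>0$ such that*
$$\Big|\sum_{t=0}^{n-1}(H(z_t)-\theta)\Big|\le C_0+\eta\sum_{t=0}^{n-1}\Big(|z_{t+1}-Fz_t|^2+\zeta(\operatorname{dist}(z_t,Z))\Big) \tag{3}$$
*whenever $\operatorname{dist}(z_t,Z)<\rho$ and $|z_{t+1}-Fz_t|<\rho$ for $0\le t<n$.*

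For $p=0$ take $F=\mathrm{id}$ and $Z=\{0\}$. From now on $p\ge1$ and $e=q-1\ge3$. Constants depend only on $p$ and $q$ unless stated otherwise. Storing digits in coordinates is an idea used by Moore [Mo]. Erasing intermediate results by recomputing them is due to Bennett [Be].

### 3.1 A finite adding machine

The machine has $q$ cells, numbered $0,\dots,e$ modulo $q$. Cell $i$ has *content* $(a_i,\kappa_i,\nu_i)\in\mathbb Z^p\times\mathbb Z^p\times\mathbb Z$. One cell is read at each tick, in cyclic order. A *gate* adds a function of the content being read to a different cell. Vector operations and inequalities are coordinatewise, and $\mathbf 1=(1,\dots,1)$.

The parameters are integers $U\ge1$ and $N\ge L\ge Q:=P+2qU$, where the constant $P$ is fixed below, and a vector $c\in\mathbb Z^p$ with $0\le c<N^eQ/q$. Write $c=\sum_{i=1}^e c_iN^{e-i}$ with $0\le c_i<N$ for $i\ge2$.

In an *initial state*, $0\le a_i<N$ for $1\le i\le e$, the *input* $\iota=\kappa_e$ satisfies $0\le\iota\le L$, and all other entries vanish. Put $A=\sum_{i=1}^e a_iN^{e-i}$. Consider the following program.

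1. For $i=e,\dots,1$, add $\lfloor(a_i+c_i+\kappa_i)/N\rfloor$ to $\kappa_{i-1}$.
2. For $i=1,\dots,e$: add $c_i+\kappa_i$ to $a_0$; add $a_0$ to $a_i$; subtract $c_i+\kappa_i$ from $a_0$; subtract $N\kappa_{i-1}$ from $a_i$.
3. Call $o=\kappa_0$ the *output*. At three successive readings of cell $0$, emit the *signals* $Q\mathbf 1$, $o-Q\mathbf 1$ and $-o$. No cell is changed.
4. For $i=1,\dots,e$, add $\lfloor(a_i-c_i-\kappa_i)/N\rfloor$ to $\kappa_{i-1}$.
5. For $i=e,\dots,1$: add cell $i$ to cell $i+1$, then subtract cell $i+1$ from cell $i$.

Steps 1 and 2 perform addition with carries:
$$A_{\rm new}=A+c+\iota-N^eo,\qquad 0\le A_{\rm new}<N^e,\qquad 0\le o\le Q. \tag{4}$$
Step 4 resets $\kappa_0,\dots,\kappa_{e-1}$ to zero. Step 5 shifts the contents by one cell and leaves cell $1$ zero. After renumbering the cells by $i\mapsto i-1$, we again have an initial state, with the same input.

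We run this program on a directed graph, whose vertices we call *statuses*. It has a main cycle $0,1,\dots,P-1$ with $P\equiv1\pmod q$, and status $u$ reads cell $u\bmod q$. Fix $P$ large enough that the program can be placed, in order, at distinct statuses strictly between $q$ and $P-q$.

At each of the statuses $2$ and $P-q+1$, both of which read cell $2$, attach a loop with $e$ further statuses reading cells $3,\dots,e,0,1$. The machine enters the loop if $\nu_2<U$, and otherwise continues on the main cycle. The first status inside each loop adds $1$ to $\nu_2$. The main status following each attachment point subtracts $U$ from $\nu_2$. Thus each loop is traversed $U$ times. Number the additional statuses $P,\dots,S-1$.

Three statuses are called *short*:

* status $0$, the *hole*;
* the status reading cell $0$ in the first loop, called *contracting*;
* the status reading cell $1$ in the second loop, called *expanding*.

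The content read at a short status is zero. All other statuses are *long*.

A *period* consists of the $Q$ ticks performed from an initial state, starting at the hole. At its end the cells are renumbered. A *run* is a concatenation of periods, each starting from the final state of the previous one, except that the input may be changed within $[0,L]^p$.

A *reading* is a pair $w=(s(w),\operatorname{con}(w))$ of a status and the content read, which occurs in some period. It determines the next status $s^+(w)$ and the previous status $s^-(w)$; at an attachment point, use $\nu_2$. It also determines the following quantities.

* $\gamma_i(w)$, for $1\le i\le e$, is the increment its gate adds to the cell read $i$ ticks earlier.
* $\operatorname{sig}(w)$ is the signal it emits.
* $\operatorname{out}(w)$ is the output, if $s(w)$ is the first signalling status.

Each is set to zero where it does not apply.

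### 3.2 A smooth recurrence

Put $R=4qS^2$ and $B=100R$. For each *level* $j\ge1$ take a machine with
$$U_j=2^{j^2}U_0,\qquad Q_j=P+2qU_j,\qquad L_j=Q_{j+1},\qquad N_j=2^{j^3}L_j .$$
The integer $U_0=U_0(p,q)$ is chosen below. Set $T_0=\delta_0=1$ and
$$T_j=Q_jT_{j-1},\qquad \delta_j=qN_j^{-e}\delta_{j-1},\qquad u_j=\delta_j/T_j .$$
Since $u_{j-1}/u_j=N_j^eQ_j/q$, greedy expansion gives vectors $c(j)\in\mathbb Z^p$ with
$$\theta/q=c(0)+\sum_{j\ge1}u_j\big(c(j)+q\mathbf 1\big),\qquad 0\le c(j)<N_j^eQ_j/q\quad(j\ge1). \tag{5}$$
The machine of level $j$ uses $c=c(j)$.

Put $W_j=(9L_j)^{2p+1}N_j^p$. Balanced mixed-radix notation gives a homomorphism $[\,\cdot\,]_j:\mathbb Z^{2p+1}\to\mathbb Z$ that is injective, and bounded by $W_j$, on the box
$$|a|\le4L_jN_j,\qquad |\kappa|,|\nu|\le4L_j .$$
We extend it linearly to real vectors. All contents and gate increments of level $j$ lie in the box of half this size. So do the signals of level $j+1$, which we regard as vectors $(0,\operatorname{sig},0)$.

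Put $\sigma_j=B^{-2}W_j^{-1}$ and $\mu_j=(B\sigma_j)^{1/U_j}$. Then
$$\log_2T_j=O(j^3),\qquad \log_2\sigma_j=-pj^3+O(j^2),\qquad \log_2\delta_j=-ej^4/4+O(j^3). \tag{6}$$

For a reading $w$ of level $j$ define
$$\operatorname{val}(w)=s(w)+B\sigma_j[\operatorname{con}(w)]_j .$$
Let $\sigma(w)=1/B$ if $w$ is short, and $\sigma(w)=\sigma_j$ if $w$ is long. Let $\mu(w)=\mu_j$ if $w$ is contracting, $\mu(w)=\mu_j^{-1}$ if $w$ is expanding, and $\mu(w)=1$ otherwise.

Fix a smooth $\chi:\mathbb R\to[0,1]$, equal to $1$ on $[-R-1,R+1]$ and supported in $[-R-2,R+2]$. At each level the functions
$$\chi_w(x)=\chi\big((x-\operatorname{val}w)/\sigma(w)\big)$$
have disjoint supports. The interval $|x-\operatorname{val}w|\le(R+1)\sigma(w)$ is the *plateau* of $w$. For a function $f$ of the readings of level $j$, write $\hat f_j=\sum_wf(w)\chi_w$.

Define integer functions of readings by
$$b_1=2Ss^+-s^-,\qquad b_2=-2Ss,\qquad b_e=s^+,\qquad b_i=0\ \text{ otherwise}.$$
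Put $\Delta_j(x)=\sum_w(\mu(w)-1)(x-\operatorname{val}w)\chi_w(x)$. For $1\le i\le e$ define
$$\varphi_j(x)=x+\sum_{l\ge j}B^{j-l}\Delta_l(B^{l-j}x),$$
$$G_{j,i}(x)=\sum_w\big(b_i(w)+B\sigma_j[\gamma_i(w)]_j\big)\chi_w(x)+1_{i=1}\,B\sigma_j\big[\widehat{\operatorname{sig}}_{j+1}(Bx)\big]_j+\sigma_jG_{j+1,i}(Bx).$$
The sums over $w$ run over the readings of level $j$. The second formula defines $G_{j,i}$ as a series, by iteration.

Both series converge in every $C^r$. For fixed $j$ and $r$, the level-$l$ term of $\varphi_j$ has $C^r$ norm $O(B^{rl}l^32^{-l^2})$. The level-$l$ term of $G_{j,i}$ has $C^r$ norm at most
$$C_r\,\sigma_j\cdots\sigma_{l-1}(B^l/\sigma_{l+1})^r=2^{-pl^4/4+O(l^3)} .$$

The terms of $\varphi_j-\mathrm{id}$ have disjoint supports, and $\mu_l\to1$ uniformly in $l$ as $U_0\to\infty$. Fix $U_0$ so that $\mu_j\ge\frac12$ and $\frac12\le\varphi_j'\le2$ for all $j$. Note also that:

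* $\varphi_j-\mathrm{id}$ and $G_{j,i}$ are supported in $[-1,S]$;
* $|G_{j,i}|\le3S^2$;
* $\varphi_j(x)=B^{-1}\varphi_{j+1}(Bx)+\Delta_j(x)$.

We study the recurrences
$$x(t+q)=\varphi_j(x(t))+\sum_{i=1}^eG_{j,i}(x(t+i)). \tag{$E_j$}$$
The *error* of a sequence at time $t$ is the absolute difference of the two sides.

Let $Y_j\subset[\frac12,S]$ be the union of the intervals $|x-\operatorname{val}w|\le R\sigma(w)$ over all readings of level $j$ other than the hole. The compact set of allowed values is
$$X_j=\{0\}\cup\bigcup_{l\ge j}B^{j-l}Y_l=Y_j\cup B^{-1}X_{j+1}\subset[0,S].$$

### 3.3 Renormalization

Let $w(t)$ be a run of level $j$, with holes at the times $t_n=t_0+nQ_j$. Let $\iota_n$ be the input of the period starting at $t_n$. Given a sequence $x$, put $x'(n)=Bx(t_n)$. We say that $x$ *lies over* the run if each $x(t)$ is in the plateau of $w(t)$ and
$$\iota_n-\iota_{n-1}=\widehat{\operatorname{sig}}_{j+1}(x'(n)). \tag{7}$$

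In this case put $y(t)=x(t)-\operatorname{val}w(t)$. In $(E_j)$, the terms $b_i$ add up to the change of status. The gate and signal terms add up to the change of content. Subtracting them turns $(E_j)$ into the following equation, with the same error:
$$y(t+q)=\psi(t)+\sum_{\substack{1\le i\le e,\ n\\ t+i=t_n}}\sigma_jG_{j+1,i}(x'(n)). \tag{8}$$
Here $\psi(t)=B^{-1}\varphi_{j+1}(x'(n))$ if $t=t_n$, and $\psi(t)=\mu(w(t))y(t)$ if $t$ is not a hole time.

Follow one cell, in $Q_j$ steps of $q$ ticks, from $t_n$ to $t_{n+q}$. It is first contracted $U_j$ times. Then it receives the contributions of the holes $t_{n+1},\dots,t_{n+e}$, with indices $i=1,\dots,e$ respectively, because $Q_j\equiv1\pmod q$. Finally it is expanded $U_j$ times. So, in the absence of errors, its successive values after $t_n$ are
$$y=\alpha\Big(\varphi_{j+1}(x'(n))+\sum_{i=1}^lG_{j+1,i}(x'(n+i))\Big). \tag{9}$$
First $\alpha$ decreases from $1/B$ to $\sigma_j$, then $l$ increases from $0$ to $e$, and then $\alpha$ returns to $1/B$. At long readings $\alpha=\sigma_j$. At time $t_{n+q}$, equation (9) is exactly $(E_{j+1})$ for $x'$. An error made in one step is amplified by at most $1/(B\sigma_j)$.

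**Lemma 4.** *Suppose that a sequence $x$, defined on an interval of integers, satisfies $\operatorname{dist}(x(t),X_j)\le r\le\sigma_{j+1}/B$ and has errors at most $\varepsilon\le\sigma_j/Q_j$ in $(E_j)$. After deleting $O(Q_j)$ terms at each finite end, $x$ lies over a run. Moreover $\operatorname{dist}(x'(n),X_{j+1})\le Br$, and $x'$ has errors at most $Q_j\varepsilon/\sigma_j$ in $(E_{j+1})$.*

*Proof.* Each $x(t)$ lies in the plateau of a unique reading $w(t)$, with status $s(t)$. If it is the hole, then $Bx(t)$ is within $Br$ of $X_{j+1}$, and so lies in a plateau of level $j+1$. In particular all signals that occur are integer vectors.

*Statuses.* The terms of $(E_j)$ other than the statuses and the $b_i$ have total size at most $(3R+3q+7)/B<1$, including the error. Hence
$$s(t+q)-s(t)+s^-(w(t+1))-s^+(w(t+e))=2S\big(s^+(w(t+1))-s(t+2)\big).$$
The left side has absolute value less than $2S$, so both sides vanish. Away from $2q$ terms at each end, we obtain first $s(t+1)=s^+(w(t))$ and then $s(t)=s^-(w(t+1))$.

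*Contents.* Suppose that $w(t)$ and $w(t+q)$ are both long. After the status terms cancel, the terms that are not integer multiples of $B\sigma_j$ have total size at most $(2R+3+3eS^2)\sigma_j<B\sigma_j$. Therefore
$$[\operatorname{con}w(t+q)]_j=\Big[\operatorname{con}w(t)+\sum_i\gamma_i(w(t+i))+\widehat{\operatorname{sig}}_{j+1}(Bx(t+1))\Big]_j. \tag{10}$$
By injectivity of the code, each traversal of a loop increases $\nu_2$ by one. So a hole occurs within $O(Q_j)$ ticks.

The $e$ readings after a hole display an initial state. Indeed, these statuses only read initial contents, apart from the entry $\nu_2$, and $\nu_2=0$ because the status before $2$ was $1$.

By induction using (10), the following readings are those of the period with this initial state. The only long reading not covered by (10) is the first long reading of cell $0$. Since the hole, this cell has received only status terms and $U_j$ contractions. At that reading, therefore, $|x-s|\le(S+1)\sigma_j+Q_j\varepsilon\le(S+2)\sigma_j$. This forces its content to be zero, as required.

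Applying (10) across the next hole shows that the next period starts from the final state of this one, with the input changed according to (7). So $x$ lies over a run. The error bound for $x'$ follows from (8) and (9). ∎

### 3.4 The invariant set

Let $F$ send $(x(0),\dots,x(q-1))$ to $(x(q),\dots,x(2q-1))$ according to $(E_1)$. It is a composition of $q$ diffeomorphisms, each changing one coordinate increasingly. So it is an orientation-preserving diffeomorphism.

Let $Z$ be the set of initial $q$-tuples of solutions $x:\mathbb Z\to X_1$ of $(E_1)$. It is compact and invariant. Let the boxes $\Pi_i$ be the $q$-fold products of plateaus of level $1$. Put
$$h=c(0)+q\,\widehat{\operatorname{out}}_1,\qquad H(x_0,\dots,x_e)=\sum_ih(x_i).$$

*$Z$ is nonempty.* Fix $J$, and truncate the recursive definitions by setting $\varphi_{J+1}=\mathrm{id}$ and $G_{J+1,i}=0$. At level $J+1$ take the zero solution, which emits no signals. We descend one level at a time.

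Given the solution $x'$ of level $j+1$, let $\iota_n$ be the sum of its signals from its latest hole up to time $n$. By step 3 of the program, $0\le\iota_n\le L_j$. Addition modulo $N_j^e$ is invertible, so there is a bi-infinite run of level $j$ with these inputs. Define $y$ by (9). The bracket in (9) has absolute value at most $S+3eS^2\le R$. So $x=\operatorname{val}w+y$ is an $X_j$-valued solution lying over the run.

We reach an $X_1$-valued solution of the truncated recurrence of level $1$. As $J\to\infty$ the truncated functions converge uniformly, and a subsequential limit solves $(E_1)$.

*$Z$ is totally disconnected.* By Lemma 4, a point of $Z$ gives solutions $x_1$, $x_2=x_1'$, $x_3=x_2',\dots$ at all levels, where $t_0$ is always taken to be the first nonnegative hole time. On a connected subset of $Z$, all readings at all levels are constant. Hence so are all the numbers $G_{j,i}(x_j(t))$.

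For two points of such a subset, put $D_j=\sup_t|x_j(t)-\tilde x_j(t)|\le S$. By (9), $D_j\le2D_{j+1}/B$. Hence $D_1=0$.

### 3.5 Proof of (3)

Put $o_j(x)=\widehat{\operatorname{out}}_j(B^{j-1}x)$ and
$$d_j=q\delta_{j-1}o_j-q\delta_jo_{j+1}-u_j\big(c(j)+q\mathbf 1\big).$$
Then $|d_j|\le C\delta_{j-1}Q_{j+1}$, and (5) gives $\sum_{j\ge1}d_j=h-\theta/q$.

Concatenate the coordinates of $z_0,\dots,z_{n-1}$ into one sequence $x$. The left side of (3) is $|\sum_t(h(x(t))-\theta/q)|$. Set
$$r_j=B^{-j-1}\sigma_{j+2},\qquad \varepsilon_j=\prod_{l=1}^{j+1}\frac{\sigma_l}{Q_l}.$$
Call a time $t$ *$j$-bad* if $\operatorname{dist}(x(t),X_1)>r_j$, or if the error in $(E_1)$ at $t$ is defined and exceeds $\varepsilon_j$.

**Claim.** On an interval without $j$-bad times, $|\sum_td_j(x(t))|\le C\delta_{j-1}T_{j+1}^2$.

Lemma 4 applies successively at the levels $1,\dots,j+1$. Deleting $O(T_{j+1})$ terms at each end changes the sum by an admissible amount. So we may assume that the interval is nonempty and consists of whole periods of level $j+1$. Let $T$ be its length.

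The function $o_j(x(t))$ vanishes unless $t$ is a hole time at all levels below $j$. Hence $O_j=\sum_to_j(x(t))$ is the total output of level $j$, and likewise for $O_{j+1}$. Let $I$ be the total input of level $j$. Summing (4) gives
$$|N_j^eO_j-I-c(j)T/T_j|\le N_j^e. \tag{11}$$

By (7), the input of level $j$ differs by a constant vector from the sum of the signals of level $j+1$ since its latest hole. That sum takes both values $0$ and $L_j\mathbf 1$, while the input stays in $[0,L_j]^p$. So the constant is zero. During a period of level $j+1$ with output $o$, the input therefore equals $Q_{j+1}\mathbf 1$ for $q$ periods of level $j$, equals $o$ for the next $q$, and is zero otherwise. Thus
$$I=qO_{j+1}+q\mathbf 1\,T/T_j .$$
Substitute this in (11) and multiply by $\delta_j$. The result is $|\sum_td_j(x(t))|\le q\delta_{j-1}$, which proves the claim.

Let $n_j$ be the number of $j$-bad times. The claim gives
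$$\Big|\sum_{t}(H(z_t)-\theta)\Big|\le C\sum_{j\ge1}\delta_{j-1}T_{j+1}^2(1+n_j). \tag{12}$$
Take $C_0=C\sum_j\delta_{j-1}T_{j+1}^2$. It is finite by (6), and it does not depend on $\theta$.

Let $\mathcal E$ be the sum on the right of (3). The errors of $x$ at the times belonging to $z_t$ are at most $C_\theta|z_{t+1}-Fz_t|$. Therefore
$$n_j\le C_\theta'\big(\varepsilon_j^{-2}+\zeta(r_j)^{-1}\big)\mathcal E .$$
By (6), $\varepsilon_j^{-2}=2^{2pj^4/4+O(j^3)}$ and $\zeta(r_j)^{-1}=2^{O(j^{15/4})}$. **Since $e>2p$**, we have
$$\sum_j\delta_{j-1}T_{j+1}^2\big(\varepsilon_j^{-2}+\zeta(r_j)^{-1}\big)<\infty .$$
Choose $J$ so that the terms $n_j$ with $j>J$ contribute at most $\eta\mathcal E$ to (12). Then choose $\rho$ so small that $n_j=0$ for $j\le J$. This proves Proposition 3. ∎

## 4. Prescribing a return map in a conformal class

Let $d=m-1\ge2$. We shall realize $F$ exactly as the return map of a local gradient flow of the given metric.

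Let $(\Sigma,\gamma)$ be the round $d$-sphere, and put $g_0=\gamma+ds^2$. Given a metric $g$ on $\Sigma\times[0,\ell]$, a *lens* is a smooth function $\tau$ such that $ds(\nabla^g\tau)>0$ and $\tau-s$ vanishes to infinite order on the boundary. Its gradient lines, from $s=0$ to $s=\ell$, define a diffeomorphism of $\Sigma$, called its *holonomy*.

**Lemma 5.** *Let $D\Subset D^+$ be open spherical caps. Let $\psi\in\operatorname{Diff}(\Sigma)$ be isotopic to the identity by an isotopy compactly supported in $D$. Then there is $\ell$ with the following property. For all $(g,\psi')$ sufficiently $C^\infty$-close to $(g_0,\psi)$, some lens for $g$ has holonomy $\psi'$, and its gradient lines starting in $D\times\{0\}$ stay in $D^+\times[0,\ell]$.*

We use the Nash–Moser theorem in the following form [Ha, III.1.1.3]: a smooth tame map between tame Fréchet manifolds is open if its derivative has a smooth tame family of right inverses. For related uses of it see [AC, AG].

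*Proof.* First take $\ell=1$. The smooth functions vanishing to infinite order on the boundary form a tame space [Ha, II.1.3]. Let $Y:\Sigma\times[0,1]\to\Sigma$ assign to each point the initial point of its gradient line. Then $\mathcal P(\tau,g)=Y(\cdot,1)$ is the inverse of the holonomy.

The maps $Y$ and $\mathcal P$ are smooth tame in $(\tau,g)$. Indeed, the map from isotopies starting at the identity to their generating vector fields is a smooth tame bijection. Its derivative is tamely inverted by variation of constants, so its inverse is smooth tame by [Ha, III.1.1.1].

In the coordinates $(y,t)=(Y,\tau)$ we have $g=|\nabla\tau|^{-2}dt^2+\gamma_t$. Put $A=|\nabla\tau|^{-2}\gamma_t^{-1}$, a symmetric contravariant tensor on $\Sigma$ depending on $t$. Differentiating $\langle\nabla\tau,\nabla Y\rangle=0$ in the direction $\dot\tau=f$ gives $\partial_t\dot Y=-A\,d_yf$. So the variation of $\mathcal P$ is $w\circ\mathcal P$, where
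$$w=-\int_0^1A\,d_yf\,dt .$$

Fix finitely many $\chi_r\in C_c^\infty(0,1)$ and put $A_r=\int\chi_rA\,dt$. For $f=\sum_r\chi_r(t)f_r(y)$ we obtain, using the round divergence,
$$w=\sum_rf_r\operatorname{div}A_r-\operatorname{div}\Big(\sum_rf_rA_r\Big).$$
Suppose that
$$\text{the pairs }(A_r,\operatorname{div}A_r)\text{ span }\operatorname{Sym}^2T_y\Sigma\oplus T_y\Sigma\text{ at every }y. \tag{13}$$
This is an open condition on $(\tau,g)$. Given $w$, take the pointwise least-norm solution of
$$\sum_rf_rA_r=0,\qquad \sum_rf_r\operatorname{div}A_r=w .$$
This gives a smooth tame right inverse of $D_\tau\mathcal P$, since it is built from $Y$ by differentiation, integration, composition, inversion and pointwise algebra. So $(\tau,g)\mapsto(\mathcal P(\tau,g),g)$ is open wherever (13) holds.

Next we find lenses for $g_0$ that satisfy (13) and are arbitrarily close to $s$. Choose functions $v_r$ on $\Sigma$ whose $3$-jets span the space of $3$-jets at every point. Then the pairs $(\operatorname{Hess}v_r,\operatorname{div}\operatorname{Hess}v_r)$ span the space in (13). Choose nonzero $\beta_r\in C_c^\infty(0,1)$ with disjoint supports. The functions $1,\beta_r,\beta_r''$ are linearly independent, so we can choose the $\chi_r$ with
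$$\int\chi_r=0,\qquad\int\chi_r\beta_{l}''=0,\qquad\int\chi_r\beta_{l}=1_{r=l} .$$
Put $\Psi=\sum_r\beta_r(s)v_r(y)$ and $\tau_0=s+\epsilon\,\partial_s\Psi$. The gradient lines are displaced by $\epsilon\nabla_y\Psi+O(\epsilon^2)$. Hence, identifying tensors by means of $\gamma$,
$$A=\gamma^{-1}-2\epsilon\big(\partial_s^2\Psi\,\gamma^{-1}+\operatorname{Hess}_y\Psi\big)+O(\epsilon^2),\qquad A_r=-2\epsilon\operatorname{Hess}v_r+O(\epsilon^2)$$
in every $C^n$ norm. So (13) holds for small $\epsilon>0$. Fix such an $\epsilon$.

On $\Sigma\times[0,2]$, follow a lens near $\tau_0$ by the mirror lens $2-\tau_0(y,2-s)$. For $g_0$, the holonomy of the mirror lens is inverse to that of $\tau_0$. By openness, there is a neighbourhood $\mathcal U$ of the identity all of whose elements are holonomies of such double lenses, for every $g$ near $g_0$. If $\epsilon$ and the neighbourhoods are small, the gradient lines move by less than $\operatorname{dist}(D,\Sigma\setminus D^+)$ in $\Sigma$.

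Finally, subdivide the isotopy to write $\psi=\psi_n\circ\dots\circ\psi_1$, with each factor supported in $D$ and in the interior of $\mathcal U$. Replace the last factor by $\psi'\psi^{-1}\psi_n$, and concatenate $n$ double lenses. ∎

**Proposition 6.** *Let $F$ be an orientation-preserving diffeomorphism of $\mathbb R^d$. Let $\Pi_i$ be finitely many disjoint closed boxes, let $\alpha_i\in2\Gamma$, and let $\lambda>0$. Then there exist an open set $O\subset M$, a smooth submersion $\tau:O\to\mathbb R/\lambda\mathbb Z$, and an embedded copy of $\mathbb R^d$ in $\tau^{-1}(0)$, contained in a small ball, with the following property.*

*The flow $\Phi_t$ of $\nabla^g\tau/|\nabla^g\tau|^2$ satisfies $\Phi_\lambda(z)=F(z)$ for $z\in\Pi_i$, and this orbit segment, closed up in the ball, has class $\alpha_i$.*

*Finitely many such systems can be realized with disjoint sets $O$ and disjoint balls.*

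*Proof.* Take normal coordinates $x=(y,s)\in\mathbb R^d\times\mathbb R$ on a ball of small radius $r_0<\lambda/3$ about a point $o$. Put $r=|x|$, and write $\bar x=(y,-s)$.

*The neck.* Let $\chi_0:\mathbb R\to[0,1]$ be smooth and even, equal to $0$ for $|s|\le\frac14$ and to $1$ for $|s|\ge\frac12$. Put
$$\tau_1(y,s)=s\sqrt{1+\chi_0(s)|y|^2/s^2}.$$
This function is odd in $s$, equals $\pm r$ for $\pm s\ge\frac12$, and has the $s$-axis as a regular gradient line. Choose small caps $D\Subset D^+$ about the north pole. By symmetry, for $\omega\in\overline{D^+}$, the Euclidean gradient line entering the unit ball at $\bar\omega$ leaves it at $\omega$.

On $\{r\le\varepsilon\}$, near the axis, set $\tau=\varepsilon\tau_1(x/\varepsilon)$. Its $g$-gradient lines lead from $\varepsilon\bar\omega$ to $\varepsilon\mathcal N_\varepsilon(\omega)$. The rescaled metrics converge to the Euclidean metric, so $\mathcal N_\varepsilon\to\mathrm{id}$ smoothly as $\varepsilon\to0$.

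*The long tubes.* Choose distinct $\omega_i\in D$. Since $\alpha_i\in2\Gamma$, it is represented by the square of a loop, and such a square preserves orientation. As $m\ge3$, we can deform these representatives to embedded loops, disjoint except at $o$. We arrange that the $i$-th loop leaves the ball along the ray $\omega_i$, returns along the ray $\bar\omega_i$, and otherwise avoids the ball.

Parametrize each loop by $[0,\lambda]$, with parameter $r$ on the first ray and $\lambda-r$ on the last. Away from $o$, extend the parameter to a function $\tau$ near the loop whose gradient is tangent to the loop. Keep $\tau=r$ and $\tau=\lambda-r$, respectively, where $r\le r_0/2$. This is possible by a partition of unity, since only a $1$-jet is prescribed along the loop.

By Gauss's lemma the gradient lines are radial where $r\le r_0/2$. So the line leaving along a ray $\omega$ near $\omega_i$ returns along the ray $\overline{\Psi_i(\omega)}$. Here $\Psi_i$ is an orientation-preserving local diffeomorphism fixing $\omega_i$, and it does not depend on $\varepsilon$.

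*The correction.* We use the disc theorem [Hi, Ch. 8, §3]: for $d\ge2$, two equally oriented embeddings of a finite disjoint union of closed $d$-discs in $\mathbb R^d$ differ by a compactly supported isotopy. It applies to boxes after enlarging them slightly.

Choose a diffeomorphism $\jmath:\mathbb R^d\to D$ that takes each $\Pi_i$ into a sufficiently small neighbourhood of $\omega_i$. Then choose $\psi$ as in Lemma 5 with
$$\psi\circ\Psi_i\circ\jmath=\jmath\circ F\quad\text{on }\Pi_i\text{, for every }i .$$
Cutting off $\mathcal N_\varepsilon$ to a diffeomorphism of $\Sigma$, we obtain $\psi_\varepsilon\to\psi$ with $\psi_\varepsilon\circ\mathcal N_\varepsilon\circ\Psi_i\circ\jmath=\jmath\circ F$ on $\Pi_i$.

Let $\ell$ be given by Lemma 5, and put $r_1=\varepsilon\exp\ell$. On the shell $\varepsilon\le r\le r_1$, in the coordinates $(\omega,\log(r/\varepsilon))$, the metric $r^{-2}g$ converges smoothly to $g_0$. It has the same gradient lines as $g$. So for small $\varepsilon$ there is a lens $\tau_2$ on this shell with holonomy $\psi_\varepsilon$. Set

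* $\tau=\varepsilon\exp\tau_2$ on the part of the shell over $D^+$;
* $\tau=r$ on the cone over $D^+$, for $r_1\le r<r_0/2$;
* $\tau=-r$ on the mirror cone, for $\varepsilon\le r<r_0/2$.

Modulo $\lambda$, these definitions fit smoothly with the neck and with the parts of the long tubes where $r>r_0/4$. Embed $\mathbb R^d$ by $z\mapsto r_1\jmath(z)$, and subtract $r_1$ from $\tau$. A gradient line starting at $z\in\Pi_i$ passes through the $i$-th tube, the neck and the lens. It arrives at $F(z)$ when $\tau$ has increased by $\lambda$.

For several systems, use disjoint balls and disjoint loops avoiding the other balls. ∎

## 5. Proof of Theorem 1

Write $\|\cdot\|$ for the norm whose unit ball is $K$.

### 5.1 An invariant set for each pair of vertices

Let $\pm v$ be vertices of rank $p+1$. The hypothesis says that $q:=m-1\ge2p+2$. Choose a basis $f_0,\dots,f_p\in2\Gamma$ of the smallest rational subspace containing $v$, and put $E=\sum_{a\ge1}\|f_a\|$. Choose $\lambda>EC_0$ such that
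$$\lambda v=n_0f_0+\sum_{a=1}^p\theta_af_a\qquad\text{with }n_0\in\mathbb Z .$$
This is not circular, because $C_0$ does not depend on $\theta$.

Apply Proposition 3 to $\theta$, and discard the boxes that miss $Z$. Then apply Proposition 6 with
$$\alpha_i=n_0f_0+\sum_{a=1}^pH_a(\Pi_i)f_a .$$
By (3) with $n=1$, we have $\|\alpha_i-\lambda v\|\le\lambda$. Do this disjointly for all pairs of vertices.

Fix a closed $H_1(M;\mathbb R)$-valued $1$-form $\Omega$ whose integral over each loop is the class of that loop. We may take it to vanish on the small balls of Proposition 6.

For one pair $\pm v$, let $\Lambda=\bigcup_{0\le t\le\lambda}\Phi_t(Z)$. It is compact and invariant. Put $g_1=|d\tau|_g^2\,g$ on $O$. In the local coordinates $\Phi_t(z)$, with $z$ near $Z$ and $|t|\le\lambda$, the field $\partial_t$ is a $g_1$-unit normal to the levels of $t$. Hence, for some $c>0$,
$$g_1\ge dt^2+c\,|dz|^2. \tag{14}$$

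Choose a smooth function $V\ge0$ that vanishes on $\Lambda$ and satisfies
$$V(\Phi_tz)\ge\zeta(2\operatorname{dist}(z,Z)) \tag{15}$$
in these coordinates. To construct it, note that $2\operatorname{dist}(z,Z)\le C\operatorname{dist}(\Phi_tz,\Lambda)$. Take smooth cutoffs $\chi_n\ge0$, with $C^r$ norms $O(2^{rn})$, equal to $1$ at distance at least $2^{-n-1}$ from $\Lambda$ and to $0$ at distance at most $2^{-n-2}$. Let $V=\sum_n\zeta(C2^{-n})\chi_n$, summed over large $n$. This is smooth because $\zeta$ decays faster than every power.

Put $g_2=(1+V)^2g_1$.

**Lemma 7.** *There are a neighbourhood $O_1$ of $\Lambda$ and a constant $C_1$ such that every piecewise smooth path $\gamma$ in $O_1$ satisfies*
$$\Big\|\int_\gamma\Omega\Big\|\le\operatorname{length}_{g_2}(\gamma)+C_1 .$$

*Proof.* Lift $\tau\circ\gamma$ to a real function. Reversing $\gamma$ if necessary, assume that its final value is at least its initial value. Mark the first time it lies in $\lambda\mathbb Z$. Then mark, successively, each first time it differs by $\pm\lambda$ from its value at the previous mark.

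If $O_1$ is small, the marked points $z_0,z_1,\dots$ lie in $\mathbb R^d$, near $Z$. They cut $\gamma$ into $n_+$ forward steps, $n_-$ backward steps, and at most two end pieces. We have $n_+-n_-\ge-1$.

Each piece has the form $u\mapsto\Phi_{t(u)}(z(u))$, with $|t(u)|\le\lambda$ and $z(u)$ near $Z$. Since $Z$ is compact and totally disconnected, the paths $z(u)$ have uniformly small diameter when $O_1$ is small. In particular each stays in one box. The form $\Omega$ is closed and vanishes on $\mathbb R^d$. So its integral is bounded on the end pieces, equals $\alpha_i$ on a forward step starting in $\Pi_i$, and equals $-\alpha_i$ on a backward step ending in $\Pi_i$.

Let $\lambda+x_n$ be the $g_2$-length of the step starting at $z_n$. Put $l_n=\max_u|z(u)-z_n|$ and $r_n=\operatorname{dist}(z_n,Z)$. By (14), $\lambda+x_n\ge\sqrt{\lambda^2+cl_n^2}$, so $x_n\ge c'l_n^2$.

If $l_n\ge r_n/2$, this gives $x_n\ge c'r_n^2/4$. Otherwise (15) gives $V\ge\zeta(r_n)$ along the step, so $x_n\ge\lambda\zeta(r_n)$. For a forward step we also have $|z_{n+1}-Fz_n|\le Cl_n$. Thus every forward step satisfies
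$$|z_{n+1}-Fz_n|^2+\zeta(r_n)\le C_2x_n ,$$
with a constant $C_2$ that does not change when $O_1$ shrinks.

Choose $\eta>0$ with $E\eta C_2\le1$. Shrink $O_1$ so that $r_n$ and $Cl_n$ are smaller than the corresponding $\rho$ of Proposition 3. By (3), on a string of $n$ consecutive forward steps, the integral of $\Omega$ differs from $n\lambda v$ by at most $\lambda$ plus the sum of the excesses $x$ of those steps.

There are at most $n_-+1$ maximal such strings. On each backward step the integral differs from $-\lambda v$ by at most $\lambda$. Since $\|v\|=1$,
$$\Big\|\int_\gamma\Omega\Big\|\le|n_+-n_-|\lambda+(2n_-+1)\lambda+\sum_nx_n+C\le(n_++n_-)\lambda+\sum_nx_n+C_1 .$$
The right side is at most $\operatorname{length}_{g_2}(\gamma)+C_1$. ∎

### 5.2 The global metric

The last step is Hedlund's barrier argument. Let $\Lambda$ and $O_1$ now denote the disjoint unions over all pairs of vertices, with a common constant $C_1>0$. We may assume that $O_1$ is relatively compact in the domain of $g_2$. Choose an open set $O_2$ with $\Lambda\subset O_2\Subset O_1$.

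Extend $g_2|_{O_1}$ to a smooth metric on $M$ conformal to $g$. Multiply it by a smooth function that is at least $1$ everywhere, equals $1$ on $\Lambda$, and is a large constant outside $O_2$. We obtain a smooth metric $g'$ conformal to $g$ such that:

* $\|\Omega(w)\|\le\frac12|w|_{g'}$ for tangent vectors $w$ based outside $O_2$;
* every path from $M\setminus O_1$ to $\overline{O_2}$ has length at least $2C_1$.

We claim that $\|[\gamma]\|\le\operatorname{length}_{g'}(\gamma)$ for every loop $\gamma$. If $\gamma$ lies in $O_1$, apply Lemma 7 to its iterates.

Otherwise, base $\gamma$ outside $O_1$. Let $n$ be the number of its excursions into $O_1$ that meet $\overline{O_2}$. In each of them, apply Lemma 7 to the arc between the first and last visits to $\overline{O_2}$. The rest of $\gamma$ lies outside $O_2$ and has length $L\ge2nC_1$. Hence
$$\|[\gamma]\|\le\big(\operatorname{length}_{g'}(\gamma)-L\big)+nC_1+L/2\le\operatorname{length}_{g'}(\gamma).$$
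This proves the claim, and therefore $\mathcal B(g')\subset K$.

Conversely, let $\pm v$ be a pair of vertices. Follow an orbit in the corresponding invariant set for time $n\lambda$, starting in $Z$, and close it up in the small ball. The resulting loop has $g'$-length $n\lambda+O(1)$. By (3), its class is $n\lambda v+O(1)$. Letting $n\to\infty$ gives $\|v\|_{g'}\le1$. By symmetry and convexity, $K\subset\mathcal B(g')$. ∎
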